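\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\gFS}{g_{\mathrm{FS}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[From the Fubini--Study metric to the blowdown soliton]{Ricci flow connects the Fubini--Study metric to the blowdown soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
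We prove that on $\CP^n$, $n\geq 2$, there are metrics arbitrarily close to the Fubini--Study metric whose Ricci flow contracts a hyperplane, remains smooth elsewhere, and has the blowdown soliton of Feldman, Ilmanen and Knopf as its singularity model. For $n=2$ this confirms a conjecture of Garfinkle, Isenberg, Knopf and Wu. It follows that in every even dimension $\geq 4$ there are almost $1/4$-pinched metrics whose Ricci curvature becomes unbounded below under the flow. Combined with recent results of Li and of Kim and Ozuch, our theorem determines the possible singularities of all metrics near the Fubini--Study metric on $\CP^2$.
\end{abstract}

\maketitle

\section{Introduction}

Applications of the Ricci flow to positively curved manifolds depend on how much positivity survives along the flow. Positive sectional curvature, $\sec>0$, survives in dimension three \cite{Ha82}. In all dimensions, Brendle and Schoen \cite{BS09} showed that a strictly $1/4$-pinched metric keeps $\sec>0$ and becomes round, and that a weakly $1/4$-pinched metric keeps $\sec\geq0$.

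Without pinching, $\sec>0$ can be lost. This happens for certain homogeneous metrics \cite{BW07,CW15,AN16,GZ25}, some of which even lose $\Ric>0$, and for metrics on $\mathbb S^4$ and $\CP^2$ with almost flat planes \cite{BK23}. On the other hand, DeVito, Gonz\'alez-\'Alvaro and Zarei \cite{DGZ} proved that it never happens for homogeneous metrics on compact rank one symmetric spaces. These results leave open what the flow does just below the threshold $1/4$. The basic test case is a neighborhood of the Fubini--Study metric $\gFS$ on $\CP^n$, which has $1\leq\sec\leq4$.

Hamilton \cite[\S10]{Ha95} expected $\gFS$ to be stable, but Kr\"oncke \cite{Kr20} found that it is unstable in a conformal direction, see also \cite{KS19}. The instability comes from the third variation of Perelman's entropy, which gives no information on where the flow goes. Guided by the table of densities in \cite{CHI04} and by numerical simulations, Garfinkle, Isenberg, Knopf and Wu \cite{GIKW} conjectured that on $\CP^2$ these perturbations develop a local singularity modeled on the \emph{blowdown soliton}. This is the $\mathsf U_n$-invariant shrinking K\"ahler--Ricci soliton on the blow-up of $\mathbb C^n$ found by Feldman, Ilmanen and Knopf \cite{FIK03}. Our main result proves the conjecture, in every dimension.

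Fix $n\geq2$ and a point $o\in\CP^n$. Let $r$ be the $\gFS$-distance to $o$, and let $\Sigma=\{r=\pi/2\}$ be the opposite hyperplane. We say that a Ricci flow $g(t)$ on $\CP^n$ with maximal time $T<\infty$ \emph{blows down $\Sigma$} if, as $t\to T$,
\begin{enumerate}[(a)]
\item $(T-t)\max|\Rm|$ stays bounded;
\item $g(t)$ converges smoothly to a Riemannian metric on $\CP^n\setminus\Sigma$;
\item for $x\in\Sigma$, the manifolds $(\CP^n,(T-t)^{-1}g(t),x)$ converge to the blowdown soliton in the smooth pointed Cheeger--Gromov sense.
\end{enumerate}

\begin{theo}\label{THM:main}
Let $n\geq2$. The Ricci flow of $\varphi_\lambda^2\,\gFS$ blows down $\Sigma$ in each of the following cases:
\begin{enumerate}[\rm(1)]
\item $\varphi_\lambda=(1+\lambda\sin^2r)^{-1}$, and $\lambda>0$ is arbitrary.
\item $\varphi_\lambda=1+\lambda(c_0-\sin^2r)+O(\lambda^2)$, with $c_0\in\mathbb R$, is any smooth family of smooth functions on $\CP^n$ depending only on $r$, and $\lambda>0$ is sufficiently small.
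\end{enumerate}
\end{theo}

The perturbations in \cite{GIKW} have $\varphi=1+3\epsilon\cos2r$, so they belong to case (2). The blowdown soliton has a negative Ricci eigenvalue, and hence we obtain the following.

\begin{coro}\label{COR:pinching}
For every $n\geq2$ and $\delta<1/4$ there is a metric on $\CP^n$ with $\delta<\sec<1$ whose Ricci flow has $\min\Ric\to-\infty$ at the singular time, while its volume stays bounded away from zero.
\end{coro}

Thus, in even dimensions $\geq4$, no pinching constant below $1/4$ guarantees any lower bound on the Ricci curvature along the flow. Letting $\lambda\to0$, we also find an orbit of the Ricci flow that joins the two solitons.

\begin{theo}\label{THM:ancient}
For every $n\geq2$ there is an ancient Ricci flow on $\CP^n$ that blows down $\Sigma$ and converges to $\gFS$ as $t\to-\infty$, modulo scaling and diffeomorphisms.
\end{theo}

In dimension four the symmetry assumption can be removed. For this we use two recent preprints, by Li \cite{Li} and by Kim and Ozuch \cite{KO}, which are not needed for the results above.

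\begin{theo}\label{THM:dichotomy}
There is a $C^\infty$-neighborhood of $\gFS$ in the space of all metrics on $\CP^2$ such that the Ricci flow of any metric $g$ in it either
\begin{enumerate}[\rm(i)]
\item converges to $\gFS$ modulo scaling and diffeomorphisms, or
\item develops a singularity modeled on the blowdown soliton at its first singular time.
\end{enumerate}
Alternative {\rm(ii)} holds whenever Perelman's entropy satisfies $\nu(g)>\nu(\gFS)$.
\end{theo}

The blowdown soliton was known to arise from K\"ahler--Ricci flows \cite{Ma14,GS16}, and from initial metrics that already contain a large piece of it \cite{St,Sh,KO}. The flows in Theorem~\ref{THM:main} are not K\"ahler, and for small $\lambda$ they start far from the soliton. The works closest to ours in method are those of Isenberg, Knopf and \v Se\v sum \cite{IKS19} and of Appleton \cite{Ap23}, who apply the maximum principle to scale-invariant quantities of $\mathsf U_2$-invariant flows. The quantity $K$ used below and the bounds $|K|\leq1$, $p\leq1$ go back to \cite{IKS19}.

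Let us describe the proof. Our metrics are $\mathsf U_n$-invariant, and carry a function $K$ which equals $-1$ for $\gFS$ and $+1$ for the blowdown soliton. We construct a set of metrics that is invariant under the flow and has $\gFS$ in its closure. It is defined by two groups of inequalities. The first group orders the three Ricci eigenvalues. It makes $K|_\Sigma$ monotone in time, and this drives $K|_\Sigma$ to $1$. The second group forces the radius of the orbits to increase and then decrease as we move from $\Sigma$ to $o$. This rules out neckpinches and allows us to bound the curvature near $o$. Together they give a Type~I bound, after which the singularity model is identified by an ODE.

\textbf{Organization of the paper.} Section~\ref{SEC:radial} introduces our variables and their evolution equations. In Section~\ref{SEC:invariant} we define the invariant set and reduce its invariance to three boundary cases, which are treated in Section~\ref{SEC:cases}. In Section~\ref{SEC:singularity} we determine the singularity. Theorem~\ref{THM:main} and Corollary~\ref{COR:pinching} are proved in Section~\ref{SEC:main}, and Theorems~\ref{THM:ancient} and \ref{THM:dichotomy} in Section~\ref{SEC:ancient}.

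\section{Radial metrics on $\CP^n$ and their Ricci flow}\label{SEC:radial}

Write $M=\CP^n$ and $m=n-1\geq1$. We call a metric or a function \emph{radial} if it is invariant under the group $\mathsf U_n$ fixing $o=[1:0:\dots:0]$ and under complex conjugation. The Ricci flow preserves this property. A radial metric has the form
\begin{equation}\label{EQ:metric}
g=ds^2+a(s)^2\eta^2+b(s)^2g_{\CP^m},\qquad 0\leq s\leq\ell,
\end{equation}
where $\eta^2+g_{\CP^m}$ is the unit round metric of $\mathbb S^{2m+1}$, split along the Hopf fibration. At $s=0$ lies $\Sigma$, where $a=b_s=0$, $a_s=1$ and $b>0$. At $s=\ell$ lies $o$, where $a=b=0$ and $a_s=b_s=-1$. We order the orbits by $s$.

The Ricci eigenvalues in the direction of $\partial_s$, of the Hopf fiber and of the horizontal space are, respectively,
\begin{gather*}
r_0=-\frac{a_{ss}}a-2m\frac{b_{ss}}b,\qquad r_1=-\frac{a_{ss}}a-2m\frac{a_sb_s}{ab}+2m\frac{a^2}{b^4},\\
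r_2=-\frac{b_{ss}}b-\frac{a_sb_s}{ab}-(2m-1)\frac{b_s^2}{b^2}+\frac{2n}{b^2}-2\frac{a^2}{b^4}.
\end{gather*}
The Ricci flow reads $\partial_t\,ds=-r_0\,ds$, $a_t=-r_1a$, $b_t=-r_2b$. Time derivatives are always taken at a fixed point of $M$.

\subsection{A change of variables}
Let $u=b^2$ and $D=(b^2/a)\,\partial_s$. We use the scale-invariant functions
\begin{equation}\label{EQ:variables}
p=\frac{a^2}{b^2},\qquad K=\frac{bb_s}{a},\qquad e=\tfrac12Dp,\qquad E=De,\qquad F=pDK,
\end{equation}
and the abbreviations
\begin{gather*}
\eps=1-p,\qquad P=1-K^2,\qquad \kappa=1+K,\qquad \xi=eK,\qquad z=pK^2,\\
c=2e-2pK,\qquad B=E+2m\xi+2n\eps,\qquad H=e+(2m+1)pK.
\end{gather*}
All of these are smooth on $M$. Note that $Du=2Ku$, $a_s=e+pK$ and $H=pD\log(ab^{2m})$. On $\Sigma$ we have $p=0$ and $e=1$. At $o$ we have $p=1$ and $K=-1$, and $Df$ vanishes there for every smooth radial $f$. A smooth radial function is divisible by $u$ if it vanishes at $o$, and by $p$ if it vanishes on $\Sigma$. Where the denominators are positive, we also set
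\[
\chi=e/\eps=-\tfrac12D\log\eps,\qquad j=DK/P=D\artanh K.
\]
The metric \eqref{EQ:metric} is K\"ahler if $K\equiv\pm1$. For $\gFS$ we have $K=-1$, $e=\eps=u=\sin^2r$ and $D=-\tan r\,\partial_r$.

In these variables,
\begin{equation}\label{EQ:ricci}
u(r_1-r_0)=2mp(DK+P),\quad u(r_2-r_1)=B,\quad ur_2=2n-2p-F-2\xi-2mz.
\end{equation}
In an orthonormal frame adapted to \eqref{EQ:metric}, the components of $u\Rm$ are constant linear combinations of $E+2\xi+F$, $F+\xi$, $pP-\xi$, $e$, $\eps$ and $pP$. Hence, if $|K|\leq1$ and $|e|\leq\eps$, then
\begin{equation}\label{EQ:Rm}
u|\Rm|\leq C(n)\,(|E|+|F|+\eps+P).
\end{equation}

\subsection{Evolution equations}
Let $L=u(\partial_t-\Delta)$ and $\LL=L+4pKD$. On radial functions,
\[
Lf=uf_t-pD^2f-2(e+mpK)Df.
\]
The rules $L(fh)=fLh+hLf-2p\,Df\,Dh$ and $L\phi(f)=\phi'Lf-p\phi''(Df)^2$ hold for $L$ and also for $\LL$. The Ricci flow equations become
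\begin{equation}\label{EQ:up}
L\log u=4(p-n),\qquad L\log p=4n\eps.
\end{equation}
From $[\partial_t,D]=(r_0+r_1-2r_2)D$ and \eqref{EQ:ricci} we get
\begin{equation}\label{EQ:comm}
LDf=(D-2K)Lf+cD^2f+\big((2m+4)p-2mz-4\xi-4n\big)Df.
\end{equation}

\begin{lemma}\label{LEM:evolution}
Along a radial Ricci flow,
\begin{align}
L\eps&=-4np\eps+4e^2,\label{EQ:eps}\\
LK&=cDK+P(4e+2mpK),\label{EQ:K}\\
Le&=-2(e+pK)E-(6m+4)pe-2mze-4np\eps K,\label{EQ:e}\\
LH&=-2(e+pK)DH+2mpPH+8mnp\eps K,\label{EQ:H}\\
L\chi&=(c-4\chi)D\chi-4pK(1-\chi^2)-2mp\big((1+K^2)\chi+2K\big),\label{EQ:chi}\\
Lj&=(2c-4pKj)Dj+2B\notag\\
&\quad+(j+1)\big(2E-4n\eps-4(j+2)\xi+4(j-m)z-2pPj^2\big).\label{EQ:j}
\end{align}
Moreover,
\begin{equation}\label{EQ:second}
\begin{aligned}
\LL E&=-2E^2-2EF-4E\big(\xi+n+mp+(m-1)z\big)-4F(m\xi+n\eps)\\
&\quad-(12m+8)e^2-4m\xi^2+\xi\big((28m+24)p+4mz-8n\big)+8nz\eps,\\
\LL F&=F\big(2E-2F-12\xi-(8m-4)z-4e^2/p\big)+4pP\big(E+(m-2)\xi-mz\big),\\
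\LL\xi&=-2E(\xi-z+F)+2F(\xi+e^2/p)+4e^2P-4np\xi-4mz\xi-4nz\eps,\\
\LL z&=-2F^2+4F(z-\xi)-4\xi^2+8p\xi+4mzpP+4nz\eps,
\end{aligned}
\end{equation}
and, with $W=e^2+p\big((2m+1)\xi+2n\eps\big)$,
\begin{equation}\label{EQ:B}
\LL B=-B\big(2E+(4m+2)F+4\xi+(8m+4)p-4z\big)+4m(DK+P)W.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{EQ:eps} restates the second equation in \eqref{EQ:up}. Applying \eqref{EQ:comm} to $\log u$ and to $p$ gives \eqref{EQ:K} and \eqref{EQ:e}. The chain rule then yields
\[
L\log\eps=4\chi^2-4np,\qquad L\artanh K=2e(j+2)+2pK(m-j-j^2),
\]
and applying \eqref{EQ:comm} to these two functions gives \eqref{EQ:chi} and \eqref{EQ:j}. Applying \eqref{EQ:comm} to $e$ and to $K$ gives $LE$ and $L(DK)$. The formulas for $H$, $F$, $\xi$ and $z$ follow by the product rule. Finally, \eqref{EQ:B} is the sum $\LL E+2m\LL\xi-2n\LL p$, where $\LL p=4np\eps-4e^2+8p\xi$.
\end{proof}

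\subsection{The maximum principle at the singular orbits}\label{SUBSEC:max}
Call a smooth radial function $A$ a \emph{good drift} if $A\geq-2$ on $\Sigma$ and $A\leq2n$ at $o$. For a smooth radial $f$, the function $\Delta f+A\,Df/u$ equals $(2+A)f_{ss}$ on $\Sigma$ and $(2n-A)f_{ss}$ at $o$. It is therefore nonpositive at every maximum of $f$. So the usual proof of the weak maximum principle applies to systems
\begin{equation}\label{EQ:system}
(\partial_t-\Delta)f_i=A_i\,Df_i/u+\textstyle\sum_kQ_{ik}f_k+S_i
\end{equation}
with good drifts $A_i$, coefficients $Q_{ik}$ that are continuous on $M$ and nonnegative for $i\neq k$, and sources $S_i\geq0$. That is, nonnegativity of all the $f_i$ is preserved, and so is their positivity.

To bring an equation into this form we divide by $u$. If $Lf=A\,Df+Qf+S$, then
\begin{equation}\label{EQ:division}
L(f/u)=(A+4pK)D(f/u)+(Q+2KA+4n-4pP)f/u+S/u.
\end{equation}
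The value of $A$ on $\Sigma$ does not change, while at $o$ the pair $(A,Q)$ becomes $(A-4,\,Q-2A+4n)$. Once $Q$ vanishes at $o$, the coefficient $Q/u$ is smooth.

\section{An invariant set of metrics}\label{SEC:invariant}

Set
\[
\Lambda=\frac{m-1}2\geq0,\qquad \Phi=E+F-\xi-(\Lambda+1)z.
\]
We call a radial metric \emph{admissible} if the following inequalities hold on $M$:
\begin{enumerate}[({A}1)]
\item $|K|\leq1$ and $|e|\leq\eps$;
\item $DK\geq-P$ and $B\geq0$, that is, $r_0\leq r_1\leq r_2$;
\item $e\geq\eps\,(1-\tfrac54p\kappa)$;
\item $DK\leq P\min\{\Lambda K^2,2\}$;
\item $\Phi\leq0$.
\end{enumerate}
These conditions are scale-invariant and pass to smooth limits. Observe that (A1) implies $p\leq1$ and $W\geq e^2+p\eps$.

We call a radial metric \emph{nondegenerate} if the smooth functions $P/u$ and $\eps/u$ are positive on $M$. In that case $\chi$ and $j$ are smooth on $M$, with $\chi=1$ on $\Sigma\cup\{o\}$ and $j=-1$ at $o$. Consequently
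\[
Y=\frac{1-\chi}{p\kappa}
\]
is smooth as well. A metric is \emph{strictly admissible} if it is admissible and nondegenerate, and
\begin{equation}\label{EQ:strict}
\Phi<0,\qquad j<\min\{\Lambda K^2,2\},\qquad Y<\tfrac54\qquad\text{on }M.
\end{equation}

\begin{theorem}\label{THM:invariance}
The Ricci flow of a strictly admissible metric is strictly admissible for as long as it exists.
\end{theorem}

We first deal with the conditions that are governed by linear equations.

\begin{lemma}\label{LEM:linear}
Let $g(t)$ be a radial Ricci flow. If $g(0)$ is nondegenerate and satisfies {\rm(A1)}, then so does $g(t)$. If in addition $g(0)$ satisfies {\rm(A2)}, then so does $g(t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LEM:evolution},
\begin{align*}
LP&=cDP-2K(4e+2mpK)P+2p(DK)^2,\\
L\eps&=-4np\,\eps+4e^2,\\
L(1\mp\chi)&=(c-4\chi)D(1\mp\chi)+p\big({\pm4K}(1\pm\chi)-2m(1+K^2)\big)(1\mp\chi)+2mp(1\pm K)^2.
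\end{align*}
For $P$, $\eps$ and $1-\chi$, the pairs $(A,Q)$ at $o$ are $(2,-4m)$, $(0,-4n)$ and $(-2,-4m-8)$, and the drifts on $\Sigma$ are $2$, $0$ and $-2$. In each case \eqref{EQ:division} produces a good drift and $Q(o)=0$, and the source is a nonnegative smooth multiple of $u^2$. Hence $P/u>0$ and $\eps/u>0$ are preserved, and then so is $\chi\leq1$. The function $1+\chi$ equals $2$ on $\Sigma\cup\{o\}$, so it stays nonnegative by the ordinary maximum principle. This proves the first claim.

Since $r_1=r_2$ at $o$, the functions $f_1=(j+1)/u$ and $f_2=B/u^2$ are smooth. For $j+1$, the pair at $o$ given by \eqref{EQ:j} is $(0,-4n)$, and it becomes $(-4,0)$. For $B$, the pair given by \eqref{EQ:B} is $(4,-8m)$, and it becomes first $(0,-4n)$ and then $(-4,0)$. The drifts on $\Sigma$ are $4$ and $0$. Thus $(f_1,f_2)$ solves a system \eqref{EQ:system} with no sources and with off-diagonal coefficients $2$ and $4m(P/u)(W/u)\geq0$. The second claim follows.
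\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:invariance} assuming Propositions~\ref{PROP:Phi}, \ref{PROP:j} and \ref{PROP:Y}]
By Lemma~\ref{LEM:linear}, only the open conditions \eqref{EQ:strict} can fail. Suppose that one of them does, for the first time at $t_1>0$. Then
\begin{equation}\label{EQ:setting}
\begin{gathered}
g(t)\text{ is strictly admissible for }0\leq t<t_1,\\
\text{and }g(t_1)\text{ is admissible and nondegenerate.}
\end{gathered}
\end{equation}
The three propositions show that \eqref{EQ:strict} holds at $t_1$, a contradiction.
\end{proof}

\section{The three boundary cases}\label{SEC:cases}

Throughout this section $g(t)$ is a Ricci flow satisfying \eqref{EQ:setting}.

\subsection{First case: $\Phi=0$}

\begin{proposition}\label{PROP:Phi}
At time $t_1$ we have $\Phi<0$.
\end{proposition}

We compute $\LL\Phi$ from \eqref{EQ:second} and substitute $E=\Phi-F+\xi+(\Lambda+1)z$. Using $m=2\Lambda+1$, $pP=p-z$ and $e^2P=e^2-\xi^2$, we obtain
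\begin{equation}\label{EQ:Phi}
\LL\Phi=Q\Phi+\Xi,\qquad \Xi=\Gamma+(\Lambda+1)\Xi_0+\Lambda\Xi_1,
\end{equation}
where $Q$ is smooth and
\begin{align*}
\Gamma&=-4F^2+F(8p+4z-6\xi-6e^2/p),\\
\Xi_0&=-24e^2+24(2p-1)\xi+8(1-3p)z,\\
\Xi_1&=F(2F+16p-4\xi-6z)-4\xi^2+8p\xi-6\xi z\\
&\quad+2(1-\Lambda)z^2-16(\Lambda+1)z-(8\Lambda+12)pz.
\end{align*}

\begin{lemma}\label{LEM:Xi0}
Every admissible metric satisfies $\Xi_0\leq-9Pe^2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{PROP:Phi} assuming Lemma~\ref{LEM:Xi0}]
At $o$ we have $\Phi=-\Lambda-1$. By the strong maximum principle for \eqref{EQ:Phi} on $M\setminus\{o\}$, it suffices to show that $\Xi\leq0$ on the principal orbits of any admissible metric. Since $9Pe^2+4\xi^2\geq4e^2$ and $-6\xi z+2(1-\Lambda)z^2\leq8z$, Lemma~\ref{LEM:Xi0} gives
\[
\Xi\leq\Gamma-9Pe^2+\Lambda\big\{F(2F+16p-4\xi-6z)+8p\xi-4e^2-(16\Lambda+8)z-(8\Lambda+12)pz\big\}.
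\]
Below we use repeatedly that $p\xi=e\cdot pK$ and $pz=(pK)^2$.

Suppose that $F\leq0$. Then $|F|\leq pP$ by (A2), so
\[
\Gamma\leq\frac{|F|}p\,(6e^2+6p\xi-4pz)\leq9Pe^2.
\]
Also $2F+16p-6z\geq0$, so the first term in the braces is at most $4p|\xi|$. As $12p|\xi|\leq4e^2+9pz$, we get $\Xi\leq0$.

Suppose that $F>0$. Then $F\leq\Lambda z$ and $F\leq2p$ by (A4). Since $-6\xi-6e^2/p\leq\frac32z$, we have $\Gamma\leq14\Lambda pz$. The first term in the braces is at most $\Lambda z(20p+4\eps)\leq\Lambda z(16+8p)$, and $8p\xi\leq4e^2+4pz$. Altogether, $\Xi\leq\Lambda z(6p-8)\leq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:Xi0}]
We must show that
\[
\Theta:=(15+9K^2)e^2+24(1-2p)eK+8(3p-1)pK^2\geq0.
\]
For $\frac25\leq p\leq1$ we have $9p^2-19p+6\leq0$, which is equivalent to $144(1-2p)^2\leq15\cdot8(3p-1)p$. So $\Theta\geq0$ in this range, even without the term $9K^2e^2$.

Let $p\leq\frac25$ and $K\geq0$. By (A3), $e\geq\eps(1-\frac52p)\geq0$. If $p\geq\frac13$, all terms of $\Theta$ are nonnegative. If $p\leq\frac13$, then $1-2p\geq p$ and $e\geq\frac23(1-3p)$, so the second term of $\Theta$ dominates the third.

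Finally, let $p\leq\frac25$ and $K=-k\leq0$, so that $\kappa=1-k\in[0,1]$. By (A3), $e\geq\eps-\frac54\eps p\kappa$. In particular $e\geq1-3p$ and $e\geq\eps/2\geq\frac54p\eps$. Since $15+9k^2\geq24k+6k\kappa$, we have
\begin{align*}
(15+9k^2)e-24(1-2p)k&\geq6k\kappa e+24k(e-1+2p)\\
&\geq kp\big(24-\tfrac{45}2\kappa\eps\big)\geq8pk^2.
\end{align*}
Multiplying by $e$ and using $e\geq1-3p$ gives $\Theta\geq0$.
\end{proof}

\subsection{Second case: $j=\min\{\Lambda K^2,2\}$}

\begin{proposition}\label{PROP:j}
At time $t_1$ we have $j<\min\{\Lambda K^2,2\}$.
\end{proposition}

\begin{proof}
Suppose that equality holds at some point. This point is not $o$, and $0\leq j\leq\min\{\Lambda,2\}$ there. Let $J$ be one of the functions $\Lambda K^2$ and $2$ that equals $j$ at this point. The drift $A=2c-4pKj$ is good, so $(L-AD)(j-J)\geq0$ at the point.

By Proposition~\ref{PROP:Phi} and $F\geq0$, we have $E<\xi+(\Lambda+1)z$. We insert this in \eqref{EQ:j}, where $E$ has total coefficient $2(j+2)$. The coefficient of $z$ becomes
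\[
2(\Lambda+1)(j+2)+4(j+1)(j-m)\leq4(j+1)(j-\Lambda)\leq0,
\]
and we are left with
\begin{equation}\label{EQ:jbound}
(L-AD)j<(8\Lambda-10j-4j^2)\xi-4nj\eps.
\end{equation}
Recall that $|\xi|\leq\eps$ and $n=2\Lambda+2$. If $J=2$, then $\Lambda\geq2$, and the right-hand side is $(8\Lambda-36)\xi-8n\eps\leq0$. This is a contradiction.

If $J=\Lambda K^2$, then \eqref{EQ:K} and $\Lambda P=\Lambda-j$ give
\begin{align*}
-(L-AD)J&=4(\Lambda-j)(j-2)\xi-4pPj(m+j+2j^2)+2\Lambda pP^2j^2\\
&\leq4(\Lambda-j)(j-2)\xi,
\end{align*}
where we used $2\Lambda j\leq4\Lambda\leq4m$. Adding \eqref{EQ:jbound}, we find
\[
(L-AD)(j-J)<j\big((4\Lambda-2-8j)\xi-4n\eps\big)\leq0,
\]
because $|4\Lambda-2-8j|\leq4\Lambda+2$. This is again a contradiction.
\end{proof}

\subsection{Third case: $Y=5/4$}

\begin{proposition}\label{PROP:Y}
At time $t_1$ we have $Y<\frac54$.
\end{proposition}

\begin{proof}
Where $Y>0$, equations \eqref{EQ:up}, \eqref{EQ:K} and \eqref{EQ:chi} give $(L-AD)\log Y=S$, with
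\begin{align*}
A&=c-4\chi+4e+2p(1-K)j+pD\log Y,\\
S&=S_0+2m\big(\kappa/Y-p\kappa-2\eps\big)\leq S_0-2m\kappa(1-1/Y),\\
S_0&=-4\eps(2\chi^2+\chi+1)+4pK(1+\chi)-4p\chi(1-K)j.
\end{align*}
The drift is good, since $A=2$ on $\Sigma$ and $A=-6$ at $o$. If $Y=\frac54$ at some point at time $t_1$, then the smooth function $S/u$ is nonnegative there. We show that it is negative.

Wherever $\chi\geq0$ and $Y\geq1$, we have $p\kappa\leq1$ and $\chi+K=\kappa(1-pY)\leq\kappa\eps$. Using $j\geq-1$ we get $S_0\leq-4\eps+4p(\chi+K)\leq0$. Therefore $S/u\leq-2m(1-1/Y)\kappa/u$. This settles the points with $\chi\geq0$, including $o$ by continuity, because $\kappa/u>0$ on $M$.

Now let $\chi<0$ and $Y=\frac54$. Put $y=p\kappa=\frac45(1-\chi)$, so that $\kappa\geq y>\frac45$ and $pK=y-1+\eps$. The first two terms of $S_0$ add up to
\[
-8\eps\chi^2+(y-1)(8-5y)<\tfrac25y\leq\tfrac25\kappa,
\]
since $5y^2-\frac{63}5y+8$ has no real root. As $K>-\frac15$, the last term of $S_0$ is at most $4\Lambda(1-K)K^2\leq\frac{16}{27}\Lambda\leq\frac45\Lambda\kappa$. Hence $S_0<\frac25m\kappa$, and so $S<0$.
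\end{proof}

\section{The singularity of an admissible flow}\label{SEC:singularity}

This section is devoted to the following result.

\begin{theorem}\label{THM:singularity}
Let $g(t)$, $t\in[0,T)$, be a maximal Ricci flow of admissible metrics, and assume that $K>-1$ on $\Sigma$ at $t=0$. Then $g(t)$ blows down $\Sigma$. Moreover,
\begin{equation}\label{EQ:nosecondary}
\lim_{R\to\infty}\ \limsup_{t\to T}\ (T-t)\sup\big\{|\Rm|(x,t)\,:\,d_t(x,\Sigma)\geq R\sqrt{T-t}\big\}=0.
\end{equation}
\end{theorem}

\subsection{Consequences of admissibility}
Conditions (A2), (A4) and (A5) bound $F$ and $E$ from both sides. By \eqref{EQ:Rm}, every flow of admissible metrics satisfies
\begin{equation}\label{EQ:basic}
|\Rm|\leq C(n)/u,\qquad |u_t|\leq C(n).
\end{equation}
Let $\rho\in[0,\infty)$ be the coordinate on the orbits of $M\setminus\{o\}$ with $\partial_\rho=D$ and $\rho=0$ on $\Sigma$. By (A3), $Dp\geq\frac45$ wherever $p\leq\frac15$. Thus
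\begin{equation}\label{EQ:rho}
p\geq\min\{\rho/2,1/5\},\qquad|D\log u|\leq2,\qquad|D\eps|\leq2\eps,\qquad -P\leq DK\leq2P.
\end{equation}
We write $u_\Sigma$ and $K_\Sigma$ for the values on $\Sigma$. By \eqref{EQ:rho}, if $K_\Sigma=\pm1$ then $K$ is constant. In particular $K_\Sigma<1$, as $K=-1$ at $o$. On $\Sigma$ we have $Lf=uf_t-2Df$, so \eqref{EQ:up} and \eqref{EQ:K} give
\begin{equation}\label{EQ:Sigma}
u_\Sigma'=-4(n-K_\Sigma)\leq-4m,\qquad u_\Sigma K_\Sigma'=4(DK+P)|_\Sigma\geq0.
\end{equation}

The next lemma is the reason for imposing (A4) and (A5).

\begin{lemma}\label{LEM:shape}
For an admissible metric, if $K<0$ on a principal orbit, then $K<0$ on all later orbits. The same holds for $H$. In particular, $u(y)\geq\min\{u(x),u(x')\}$ whenever $x\leq y\leq x'$.
\end{lemma}

\begin{proof}
We have $DK\leq\Lambda K^2$ by (A4). By (A4) and (A5),
\[
DH=E+(2m+1)(F+2\xi)\leq(4m+3)\xi+\big(1+(2m+1)\Lambda\big)z\leq(4m+3)KH.
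\]
The claims follow from Gronwall's inequality and $Du=2Ku$.
\end{proof}

\subsection{The behavior along $\Sigma$}

\begin{lemma}\label{LEM:rigidity}
Let $g_i(t)$, $t\in[-1,0]$, be Ricci flows of admissible metrics with $u_\Sigma(0)=1$. If $K_\Sigma$ converges uniformly to a constant $k$ as $i\to\infty$, then $k=\pm1$.
\end{lemma}

\begin{proof}
Define $\rho$ using $g_i(0)$. By \eqref{EQ:basic} and \eqref{EQ:rho}, for each $R$ there is $\tau_R>0$ such that the flows have uniformly bounded geometry on $\{\rho\leq R\}\times[-\tau_R,0]$. By Shi's estimates, a subsequence converges smoothly on all these sets, in normal exponential coordinates around $\Sigma$. The limit is a possibly incomplete Ricci flow of the form \eqref{EQ:metric}. It satisfies (A1)--(A5) and $K_\Sigma\equiv k$.

Suppose that $|k|<1$. Then $P>0$ and $\eps>0$ on the limit by \eqref{EQ:rho}. By \eqref{EQ:Sigma}, the nonnegative function $j+1$ vanishes on $\Sigma$ at all times. There \eqref{EQ:j} reads $0=uj_t=6Dj+2B$. Both terms are nonnegative, so $B=0$ on $\Sigma$. The strong maximum principle for \eqref{EQ:B} shows that $B\equiv0$ at $t=0$. At that time $\LL B=uB_t\leq0$, and since $W>0$, equation \eqref{EQ:B} forces $j\equiv-1$.

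Hence $K\to-1$ as $\rho\to\infty$, and then $\chi\to1$ by (A1) and (A3). But
\begin{equation}\label{EQ:Bchi}
B=\eps\big(D\chi+2(1-\chi^2)+2m(1+K\chi)\big),
\end{equation}
so $B\equiv0$ implies $D\chi<0$. As $\chi=1$ on $\Sigma$, this is a contradiction.
\end{proof}

For the rest of this section, $g(t)$ is as in Theorem~\ref{THM:singularity}. By \eqref{EQ:Sigma}, $T<\infty$. By \eqref{EQ:basic}, $u$ converges uniformly to a continuous function $u_T$ as $t\to T$, and $g(t)$ converges smoothly to a metric $g(T)$ on $\{u_T>0\}$.

\begin{proposition}\label{PROP:Kto1}
If $u_T=0$ on $\Sigma$, then $K\to1$ as $t\to T$, uniformly for bounded $\rho$. In any case, $u_T$ does not vanish identically.
\end{proposition}

\begin{proof}
We may assume that $u_T=0$ on $\Sigma$. By \eqref{EQ:Sigma}, $K_\Sigma$ increases to some $k>-1$. Apply Lemma~\ref{LEM:rigidity} to the flows $u_i^{-1}g(t_i+u_it)$, where $t_i\to T$ and $u_i=u_\Sigma(t_i)$. It gives $k=1$, and the first claim follows from $DK\geq-P$. Since $Du=2Ku$ and $u_\Sigma\geq4m(T-t)$, we conclude that $\max u/(T-t)\to\infty$. By \eqref{EQ:basic}, this is impossible if $u_T\equiv0$.
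\end{proof}

\subsection{The behavior near $o$}

\begin{proposition}\label{PROP:pole}
There is a closed radial ball $N\subset M\setminus\Sigma$ around $o$ such that $|\Rm|$ is bounded on $N\times[0,T)$.
\end{proposition}

\begin{proof}
Take a component of $\{u_T>0\}$. At time $T$, both $b$ and $ab^{2m}\leq b^{2m+1}$ tend to zero at its end nearest to $o$. So each of $K$ and $H$ is negative on some principal orbit in this component. The differential inequalities in Lemma~\ref{LEM:shape} hold for $g(T)$, so both are negative on a common principal orbit $x_1$ with $u_T(x_1)>0$.

Let $N$ be the ball around $o$ bounded by $x_1$. Choose $t_0<T$ so that $K$ and $H$ are negative on $x_1$ for $t\in[t_0,T]$. By Lemma~\ref{LEM:shape}, they are negative on $N\times[t_0,T)$. We prove three estimates on this set.

First, $LH\leq-2(e+pK)DH$ by \eqref{EQ:H}, and $H=-(2m+1)$ at $o$. So the maximum principle gives $H\leq-h_0$ for some $h_0>0$.

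Second, we claim that $\eps\leq C\sqrt u$. The function $\eps/\sqrt u$ vanishes at $o$ and is bounded on $\partial N$. At a positive interior maximum we have $\chi=-K/2$, so (A3) gives $\frac54p(1+K)\geq1+K/2$, and hence $p\geq\frac35$. At such a point
\[
L\log(\eps/\sqrt u)=K^2+2n-(4n+2)p<0,
\]
which proves the claim. Combining the two estimates, we find $k_0>0$ and $0<u_1<\inf_tu(x_1,t)$ such that $K\leq-k_0$ and $p\geq\frac12$ wherever $u\leq u_1$.

Third, we claim that $P\leq Cu^\gamma$ for some $\gamma\in(0,1)$. At a positive maximum of $P/u^\gamma$ with $u<u_1$, we have $j=-\gamma$. By \eqref{EQ:up} and \eqref{EQ:K}, at such a point
\begin{align*}
L\log(P/u^\gamma)&=-4(2-\gamma)\xi-4(m+\gamma-\gamma^2)z+2\gamma^2pP+4\gamma(n-p)\\
&\leq8\eps-2k_0^2+(4n+2)\gamma.
\end{align*}
This is negative once $\gamma$ and $u_1$ are small, and the claim follows.

Now suppose that the curvature is unbounded on $N$. Choose $(y_i,t_i)$ such that $Q_i=|\Rm|(y_i,t_i)\to\infty$ is the maximum of $|\Rm|$ on $N\times[t_0,t_i]$. By \eqref{EQ:basic}, $u(y_i,t_i)\leq C/Q_i$. Since $|b_s|=\sqrt p\,|K|\geq k_0/2$ where $u\leq u_1$, the points $y_i$ stay at bounded distance from $o$ in the metrics $Q_ig(t_i)$. Since $|b_s|\leq1$, the distance from $o$ to $\partial N$ in these metrics tends to infinity. So Shi's estimates bound all derivatives of their curvature on balls around $o$ of any fixed radius.

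On these balls $\eps\to0$ and $P\to0$ by our estimates. Thus the rescaled functions $a$ and $b$ converge to the distance from $o$, and they do so smoothly away from $o$. The curvature therefore tends to zero away from $o$, and then uniformly on the balls by the gradient bound. This contradicts $|\Rm|(y_i)=1$.
\end{proof}

\subsection{The singularity model}

\begin{proof}[Proof of Theorem~\ref{THM:singularity}]
By Proposition~\ref{PROP:pole}, $g(t)$ converges smoothly near $o$, and $u_T>0$ on $N\setminus\{o\}$. By Lemma~\ref{LEM:shape} there is $c_1>0$ such that
\begin{equation}\label{EQ:lower}
u(y,t)\geq\min\{u(x,t),c_1\}\qquad\text{for all orbits }x\leq y\text{ in }M\setminus N.
\end{equation}
Take $x=\Sigma$. The curvature is unbounded as $t\to T$, so \eqref{EQ:basic} shows that $u_T=0$ on $\Sigma$. By \eqref{EQ:Sigma}, the ratio $u_\Sigma/(T-t)$ lies between $4m$ and $4(n+1)$. This gives the Type~I bound (a).

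For a Type~I flow, the rescalings around a fixed point subconverge to a complete gradient shrinking soliton \cite{Na10,EMT11}. So, for any $t_i\to T$, a subsequence of $g(t_i)/(4(T-t_i))$, based on $\Sigma$, converges to a metric with $\Ric+\nabla^2f=2g$. The rescaled distance from $\Sigma$ to $N$ tends to infinity because $|b_s|\leq1$. Hence the limit has the form \eqref{EQ:metric} with $s\in[0,\infty)$. By \eqref{EQ:rho} and \eqref{EQ:lower}, $\rho$ also ranges over $[0,\infty)$ on it. Proposition~\ref{PROP:Kto1} gives $K\equiv1$, so the limit is K\"ahler and $u\to\infty$ at infinity.

After averaging, we may assume that $f$ is radial. By \eqref{EQ:ricci} we have $r_0=r_1$, so $f_s=2\mu a$ for a constant $\mu$. Consequently
\begin{equation}\label{EQ:soliton}
r_0=r_1=2-2\mu(e+p),\qquad r_2=2-2\mu p.
\end{equation}
Comparing with \eqref{EQ:ricci} we find $n(1-p)-e=u(1-\mu p)$, where now $e=u\,dp/du$. On $\Sigma$ this gives $u=m$. Integrating,
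\[
p(u)=u^{-n}\exp(\mu u)\int_m^uv^m(n-v)\exp(-\mu v)\,dv.
\]
The bounds $0\leq p\leq1$ force $\mu>0$ and
\[
\int_m^\infty v^m(n-v)\exp\big(\mu(n-v)\big)\,dv=0.
\]
This integral is strictly increasing in $\mu$ and negative at $\mu=1$. So $\mu$ is uniquely determined and $\mu>1$; for $n=2$ one finds $\mu=\sqrt2$. The resulting metric is the blowdown soliton of \cite{FIK03}. It does not depend on the sequence $t_i$, which proves (c). Since $u\to\infty$ on the soliton, \eqref{EQ:nosecondary} follows from \eqref{EQ:basic}, \eqref{EQ:lower} and Proposition~\ref{PROP:pole}.

It remains to prove (b). On the soliton, $B=2\mu ue$ by \eqref{EQ:soliton}, so $e\geq0$. At a zero of $e$ we would have $E=0$, and hence $0=B=2n\eps$, contradicting \eqref{EQ:rho}. Thus $B>0$ on the soliton. Now suppose that $u_T(y)=0$ for some $y\notin\Sigma\cup N$. Then $u(y,t)\leq C(T-t)$. By \eqref{EQ:lower} and (c), the distance from $y$ to $\Sigma$ is $O(\sqrt{T-t})$. Therefore, for $t$ near $T$ and some $c_2>0$,
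\[
\partial_t\log p(y,t)=\frac{2B}u\geq\frac{c_2}{T-t}.
\]
This contradicts $p\leq1$. So $u_T>0$ on $M\setminus(\Sigma\cup\{o\})$, and (b) follows.
\end{proof}

\section{Proof of Theorem~\ref{THM:main} and Corollary~\ref{COR:pinching}}\label{SEC:main}

By Theorems~\ref{THM:invariance} and \ref{THM:singularity}, a flow blows down $\Sigma$ as soon as it is strictly admissible at one time. Both $p$ and $D$ are conformally invariant. Hence any radial metric $\varphi^2\gFS$ has
\begin{equation}\label{EQ:conformal}
\eps=e=\sin^2r,\qquad \chi=1,\qquad E=-2\eps,\qquad \kappa=-\tan r\,\partial_r\log\varphi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{THM:main}, case {\rm(1)}]
Here $K=(\lambda\eps-1)/(\lambda\eps+1)$, so the metric is nondegenerate, and $\artanh K=\frac12\log(\lambda\eps)$. It follows that
\[
j=-1,\qquad Y=0,\qquad B=2m\eps\kappa\geq0,\qquad\Phi=-(2+K)\eps-p-\Lambda z\leq-1.
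\]
So the initial metric is strictly admissible.
\end{proof}

In case (2) the inequality $j\geq-1$ may fail initially. We show that it holds at a later time.

\begin{proof}[Proof of Theorem~\ref{THM:main}, case {\rm(2)}]
After scaling we may assume that $c_0=0$. By \eqref{EQ:conformal}, $\kappa/\eps=2\lambda+O(\lambda^2)$ at $t=0$. So, by Lemma~\ref{LEM:linear}, for small $\lambda>0$ the flow is nondegenerate and satisfies (A1).

For $\lambda=0$ the flow is $\sigma(t)\gFS$, where $\sigma=1-t/T_0$ and $T_0=1/(4n+4)$. On compact subintervals of $[0,T_0)$ the flow depends smoothly on $\lambda$, by DeTurck's trick and the implicit function theorem. We expand in $\lambda$. In the linearized equations below, $L$, $D$, $p$ and $\eps$ refer to $\lambda=0$, where $c=2$ and $u=\sigma\eps$.

By \eqref{EQ:K} and \eqref{EQ:chi}, the first-order terms $\kappa_1$ and $\chi_1$ of $\kappa$ and $\chi$ satisfy
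\[
L\kappa_1=2D\kappa_1+(8\eps-4mp)\kappa_1,\qquad L\chi_1=-2D\chi_1-(4m+8)p\chi_1.
\]
They vanish at $o$, and their initial values are $2\eps$ and $0$. These two functions are themselves solutions, and solutions vanishing at $o$ are unique by Section~\ref{SUBSEC:max}. Hence $\kappa_1=2\eps$ and $\chi_1=0$ at all times. Using \eqref{EQ:Bchi} we obtain, smoothly on $M$,
\begin{equation}\label{EQ:expansion}
\kappa/\eps=2\lambda+O(\lambda^2),\qquad Y=O(\lambda),\qquad B/\eps^2=4m\lambda+O(\lambda^2).
\end{equation}
The first expansion shows that $j=D\kappa/(\kappa(2-\kappa))$ extends smoothly to $\lambda=0$, with value $-1$. So $(j+1)/\eps=\lambda w+O(\lambda^2)$ for a smooth function $w$ on $M\times[0,T_0)$.

The first-order part of \eqref{EQ:j} is $L(\eps w)=4\eps D(\eps w)+8m\eps^2-4n\eps w$, that is,
\[
(\partial_t-\Delta)w=4(\eps-p)\frac{Dw}u+\frac{8m-(4m+16)w}{\sigma}.
\]
The drift is good and $\int_0^{T_0}dt/\sigma=\infty$. By the maximum principle, $w\to2m/(m+4)$ uniformly as $t\to T_0$. Fix $t_1<T_0$ with $w(\cdot,t_1)>0$. For small $\lambda>0$, at time $t_1$ we have $-1\leq j<0$, and \eqref{EQ:expansion} gives $B\geq0$ and $Y<\frac54$. Finally $\Phi<0$, because $\Phi\leq-1$ for $\gFS$. So the metric at time $t_1$ is strictly admissible.
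\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:pinching}]
The metrics in Theorem~\ref{THM:main} converge smoothly to $\gFS$ as $\lambda\to0$. For small $\lambda$ they therefore satisfy $\delta<\sec<1$ after scaling. By (b), the volume stays bounded away from zero. By \eqref{EQ:soliton}, $(T-t)\,r_0\to(1-\mu)/2<0$ on $\Sigma$.
\end{proof}

\section{Proof of Theorems~\ref{THM:ancient} and \ref{THM:dichotomy}}\label{SEC:ancient}

For any metric $g$ on $M$, let $d(g)$ be the infimum of $\|\alpha\psi^*g-\gFS\|_{C^3}$ over all constants $\alpha>0$ and diffeomorphisms $\psi$. Fix a small $d_0>0$. On $\{d<2d_0\}$ the function $d$ is continuous, and the metrics of unit volume have uniformly bounded geometry and uniformly positive scalar curvature. In particular, along a Ricci flow in this set, $\Vol^{1/n}$ decreases at a rate between two positive constants.

\begin{lemma}\label{LEM:exit}
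Let $g_i(t)$ be Ricci flows with $g_i(0)\to\gFS$ smoothly, and suppose that $d(g_i(t))$ reaches $d_0$, for the first time at $t_i$. Translate $t_i$ to $0$ and rescale to unit volume at that time. Then, modulo diffeomorphisms, a subsequence converges smoothly to an ancient flow $g_\infty(t)$, $t\leq0$, with $d(g_\infty(t))\leq d_0=d(g_\infty(0))$.
\end{lemma}

\begin{proof}
By continuous dependence on the initial metric, $\Vol(g_i(t_i))\to0$. So the initial times of the rescaled flows tend to $-\infty$. These flows have uniformly bounded geometry and diameter on compact time intervals, and Hamilton's compactness theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:ancient}]
Consider the flows in case (1) of Theorem~\ref{THM:main}, with $\lambda_i\to0$. They lose $\sec>0$, so Lemma~\ref{LEM:exit} applies to them. The isometric actions subconverge as well, and nearby smooth actions of a compact group are conjugate. So we may take the convergence to be equivariant, and $g_\infty$ to be radial. Extend $g_\infty$ to its maximal time. By continuous dependence, it is admissible at all times.

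An admissible metric with $K_\Sigma=-1$ has $K\equiv-1$ by \eqref{EQ:rho}, and then $e=\eps$ by (A1) and (A3). Thus $Du=-2u$ and $D\eps=-2\eps$, so it is homothetic to $\gFS$. As $d(g_\infty(0))>0$, we have $K_\Sigma(0)>-1$. Theorem~\ref{THM:singularity} shows that $g_\infty$ blows down $\Sigma$.

By \eqref{EQ:Sigma}, $K_\Sigma$ has a limit $k\leq K_\Sigma(0)<1$ as $t\to-\infty$. Lemma~\ref{LEM:rigidity}, applied to rescalings at times tending to $-\infty$, gives $k=-1$. So every limit of the unit volume rescalings of $g_\infty(t)$ as $t\to-\infty$ is homothetic to $\gFS$.
\end{proof}

For Theorem~\ref{THM:dichotomy} we need the following three results.
\begin{enumerate}[(R1)]
\item Modulo scaling and diffeomorphisms, $\gFS$ is isolated among shrinking Ricci solitons on $\CP^2$ \cite{Kr16}.
\item Modulo diffeomorphisms, parabolic rescaling and time translation, there are exactly two ancient Ricci flows on $\CP^2$ that have $\nu$ bounded below and whose tangent flow at $-\infty$ is the shrinking Fubini--Study flow. One of them is that flow itself \cite[Theorem~1.5]{Li}.
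\item Let $g(t)$, $t\in[0,T)$, be a maximal Ricci flow on a closed $4$-manifold. Suppose that for some times $t_i\to T$ and points $x_i$, the metrics $\hat g_i=(T-t_i)^{-1}g(t_i)$, based at $x_i$, converge to the blowdown soliton. Suppose also that
\[
\lim_{R\to\infty}\ \limsup_{i\to\infty}\ \sup_{d_{\hat g_i}(x_i,\cdot)\geq R}|\Rm_{\hat g_i}|=0.
\]
Then the flow of every metric in a $C^{14}$-neighborhood of $g(0)$ develops a singularity modeled on the blowdown soliton at its first singular time \cite[Theorem~A and its first corollary]{KO}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{THM:dichotomy}]
By (R1) and regularity for solitons, we may choose $d_0$ so small that every shrinking soliton with $d\leq d_0$ is homothetic to $\gFS$. Consider a Ricci flow that stays in $\{d\leq d_0\}$, either up to its singular time or back to $t=-\infty$. Along it, $\nu$ is bounded and monotone \cite{Pe02}. The limits of its rescalings at that end of the time interval therefore have constant $\nu$, so they are shrinking solitons. Hence the flow converges to $\gFS$ at that end, modulo scaling and diffeomorphisms.

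Suppose that there are metrics $g_i\to\gFS$ satisfying neither (i) nor (ii). By the previous paragraph their flows leave $\{d\leq d_0\}$, so Lemma~\ref{LEM:exit} produces an ancient flow $g_\infty$. It has $\nu$ bounded below and converges to $\gFS$ as $t\to-\infty$. It is not the shrinking Fubini--Study flow, since $d(g_\infty(0))=d_0$. By (R2), it agrees with the flow constructed for Theorem~\ref{THM:ancient}, up to the listed symmetries. That flow satisfies the hypotheses of (R3), by (c) and \eqref{EQ:nosecondary}. So every metric near $g_\infty(0)$ satisfies (ii), and hence so does $g_i$ for large $i$. This is a contradiction.

Finally, in case (i) the monotonicity of $\nu$ gives $\nu(g)\leq\nu(\gFS)$.
\end{proof}

\begin{remark}
In higher dimensions, \cite{Li} provides further ancient flows that emerge from $\gFS$, so the proof of Theorem~\ref{THM:dichotomy} does not extend to them. We do not determine the singularities of those flows here.
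\end{remark}

\end{document}
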